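\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wf}{\operatorname{wf}}
\newcommand{\HS}{\mathrm{HS}}

\title{Normed spaces at weak distance at least $n^{9/14-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d_w$ denote the weak Banach--Mazur distance. For every large $n$ we construct $n$-dimensional normed spaces $X$ and $Y$ such that
$$
d_w(X,Y)\geq \frac{c\,n^{9/14}}{(\log n)^{C}},
$$
where $c$ and $C$ are absolute positive constants. This disproves the conjecture that the weak distance is always $O(\sqrt n)$.
\end{abstract}

\noindent{\bf Math. Subject Classification:} Primary: 46B06, 46B07; Secondary: 46B09, 52A23.

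\noindent{\bf Key Words and Phrases:} weak distance, random normed spaces, Gaussian matrices, trace duality.

\section{Introduction}

Let $X$ and $Y$ be real normed spaces of dimension $n$. Put
$$
\wf(X,Y)=\inf\Big\{\sum_k\|S_k\|\,\|T_k\|\ :\ \sum_k T_kS_k=I_X\Big\},
$$
where the sums are finite, $S_k:X\to Y$ and $T_k:Y\to X$. The weak distance, introduced by Tomczak-Jaegermann \cite{TJ}, is
$$
d_w(X,Y)=\max\{\wf(X,Y),\wf(Y,X)\}.
$$
Sums with a single term give the Banach--Mazur distance, so $d_w(X,Y)\leq d(X,Y)\leq n$. The question studied here is whether
\begin{equation}\label{conj}
d_w(X,Y)\leq C\sqrt n
\end{equation}
for all $X$ and $Y$. This conjecture goes back to \cite{TJ,Ru}. It is restated in \cite{ALPSW}, where it is related to the comparison of projective and injective tensor norms. The problem of the largest weak distance is also discussed in the recent survey \cite[Section 9.2]{LaS}.

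The order $\sqrt n$ is attained by $\ell_1^n$ and $\ell_2^n$, and John's theorem gives (\ref{conj}) when one of the spaces is Euclidean. Gluskin \cite{Gl} showed that the Banach--Mazur distance can be of order $n$, but his random spaces satisfy (\ref{conj}), see \cite{TJ}. Symmetric spaces were studied by Lindenstrauss and Szankowski \cite{LiS}. For arbitrary spaces Rudelson \cite{Ru} proved the upper bound $n^{13/14}$, up to a logarithmic factor. See also \cite{W} for recent estimates.

Theorem~\ref{main} shows that (\ref{conj}) fails by a factor $n^{1/7}$, up to logarithms. We do not determine the exact order of the largest weak distance.

The result follows from a trace estimate, Theorem~\ref{trace}. We construct two independent random spaces and an operator $W$ on $X$ whose trace is of order $n$, while $\tr(SWT)\leq n^{5/14+o(1)}$ for all contractions $S:X\to Y$ and $T:Y\to X$. The unit ball of $X$ is the sum of a random polytope and of a second polytope cut by thin slabs, and $W$ maps the span of the first onto the span of the second. The slabs control the part of $T$ that goes into the second polytope. They are nevertheless wide enough to let Gaussian sums through, and this forces $SW$ to send all vertices of the first polytope close to the span of a few generators of $Y$. The unit ball of $Y$ is a sum of polytopes, one for each scale of sparsity, which can be told apart on a small block of coordinates.

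The use of random polytopes and nets of operators is due to Gluskin; see \cite{MT} for the development of this method. We also use Gordon's min--max inequality, Pisier's $K$-convexity estimate, and the block decomposition of a vector that is standard in sparse recovery \cite{CRT}.

\section{Preliminaries}

Throughout, $n$ is large, and $a\lesssim b$ means $a\leq C(\log n)^Cb$ with an absolute constant $C$. We write $|\cdot|$ for the Euclidean norm and for cardinality, $B_p^N$ for the unit ball of $\ell_p^N$, $(e_i)$ for the standard basis and $P_J$ for the coordinate projection onto $\R^J$. The gauge of a symmetric convex body $U$ is $\|\cdot\|_U$. A vector is $k$-sparse if it has at most $k$ non-zero coordinates, and $\tau_k(u)$ is the Euclidean distance from $u$ to the set of $k$-sparse vectors. Thus $\tau_{k+l}(u+v)\leq\tau_k(u)+\tau_l(v)$.

For a matrix $M$, let $\rho(M)$ be the vector of Euclidean lengths of its rows, and let $[M]=\|\rho(M)\|_1$. If $g$ is a standard Gaussian vector, then
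\begin{equation}\label{rows}
[MQ]\leq[M]\,\|Q\|,\qquad |\tr(QM)|\leq[M]\max_i|Qe_i|,\qquad \E\|Mg\|_1=\sqrt{2/\pi}\,[M].
\end{equation}
Arrange the coordinates of a vector $f$ by decreasing modulus and cut them into consecutive blocks $\Delta_0,\Delta_1,\dots$ of size $k$, the last one possibly shorter. Comparing each block with the average over the preceding one gives
\begin{equation}\label{shell}
\sum_{b\geq1}|P_{\Delta_b}f|\leq\|f\|_1/\sqrt k .
\end{equation}
Hence removing the $k$ longest rows of $M$ leaves a matrix of Hilbert--Schmidt norm at most $[M]/\sqrt k$. In particular,
\begin{equation}\label{tail}
\Big(\sum_j\tau_k(Me_j)^2\Big)^{1/2}\leq[M]/\sqrt k .
\end{equation}

For an operator $u$ from $\R^p$ into a normed space $E$, let $\ell(u)=(\E\|ug\|^2)^{1/2}$. Then $\|u\|\leq\ell(u)$ and $\ell(uQ)\leq\ell(u)\|Q\|$. We use Pisier's estimate \cite[Chapter 2]{Pi} in the following form.

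\begin{theorem}\label{pisier}
Let $\phi:\R^p\to E$ be measurable with $\E\|\phi(g)\|^2<\infty$, and let $u_\phi x=\E\langle g,x\rangle\phi(g)$. Then
$$
\ell(u_\phi)\leq C\log(1+\dim E)\,(\E\|\phi(g)\|^2)^{1/2}.
$$
\end{theorem}

\begin{lemma}\label{lift}
Let $\pi:E'\to E$ be a linear map taking the unit ball onto the unit ball, with $\dim E'\leq n^2$. Every $u:\R^p\to E$ can be written as $u=\pi\tilde u$ with $\ell(\tilde u)\lesssim\ell(u)$.
\end{lemma}

\noindent{\bf Proof.} Choose a measurable $\phi$ with $\pi\phi(x)=ux$ and $\|\phi(x)\|=\|ux\|$, and take $\tilde u=u_\phi$. \qed

\section{Two random spaces}\label{spaces}

Let $\lambda$ be the largest power of $2$ with $\lambda^{14}\leq n$, and set
$$
m=\lfloor n/3\rfloor,\quad N=\lceil n\log^2n\rceil,\quad \kappa=\lfloor n/\log^2n\rfloor,\quad d=\lceil\lambda^{10}\log^3n\rceil .
$$
Each of $\sqrt m$, $\sqrt N$ and $\sqrt\kappa$ equals $\lambda^7$ up to logarithmic factors. Let
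$$
\Theta=\{0,1,2,4,\dots,\lambda\},\qquad \bar\theta=\max\{\theta,1\},\qquad k_\theta=\bar\theta^{\,2}\lambda^8\leq\lambda^{10}.
$$
Note that $|\Theta|\lesssim1$. Consider independent matrices with $N$ columns: $G$ and $G'$ with $m$ rows, $H$ with $n-d$ rows, and $Z_\theta$, $\theta\in\Theta$, with $d$ rows. In each matrix the entries are independent centered Gaussian variables whose variance is the reciprocal of the number of rows.

Define $\Psi:\R^{2N}\to\R^{3m}$ and $V\subset\R^N$ by
$$
\Psi(\xi,\eta)=(G\xi+\lambda^2G\eta,\ G'\xi,\ \lambda^2G'\eta),\qquad
V=\{\eta\in B_1^N:\|G'\eta\|_\infty\leq\lambda^{-11}\}.
$$
Define $\Phi_\theta:\R^N\to\R^{n-d}\oplus\R^d$ and $U_\theta\subset\R^N$ by
$$
\Phi_\theta u=(Hu,Z_\theta u),\qquad U_0=B_1^N,\qquad U_\theta=\theta B_1^N\cap\frac1{\theta\lambda^6}B_\infty^N\quad(\theta\geq1).
$$
For $\theta\geq1$ we have $U_\theta\subset\lambda^{-3}B_2^N$. Let $X=\R^{3m}$ and $Y=\R^n$ have the unit balls
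$$
B_X=\Psi(B_1^N\times V),\qquad B_Y=\sum_{\theta\in\Theta}\Phi_\theta U_\theta .
$$
Almost surely both sets have non-empty interior. Finally, let
$$
W(x,x',x'')=(x,0,x').
$$
Then $\tr W=m$ and
\begin{equation}\label{Wpsi}
W\Psi(\xi,\eta)=\lambda^{-2}\Psi(0,\xi)+\lambda^2(G\eta,0,0).
\end{equation}

By Lemma~\ref{rip} in the Appendix, the following estimates hold with probability $1-o(1)$. First, $\|G\|\lesssim1$ and $\max_{i,j}|G'_{ij}|\lesssim\lambda^{-7}$. Second, for all $u\in\R^N$,
\begin{equation}\label{l1}
|u|\lesssim\lambda^{-7}\|G'u\|_1+\tau_{3\kappa}(u).
\end{equation}
Third, if every $u_\theta$ is $2\lambda^{10}$-sparse, then
\begin{equation}\label{iso}
\frac12\Big(\sum_\theta|u_\theta|^2\Big)^{1/2}\leq\Big|\sum_\theta\Phi_\theta u_\theta\Big|\lesssim\Big(\sum_\theta|u_\theta|^2\Big)^{1/2}.
\end{equation}
Cut the rows of a matrix $Q$ with $N$ rows into blocks of size $\lambda^{10}$, in order of decreasing length. Then (\ref{shell}) and (\ref{iso}) give
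\begin{equation}\label{upper}
\|\Phi_\theta Q\|_{\HS}\lesssim\|Q\|_{\HS}+\lambda^{-5}[Q].
\end{equation}

The standard Gaussian vectors $\sqrt m\,(Ge_i,G'e_i)$ are independent of $Y$, and $(Ge_i,G'e_i,0)\in B_X$. By Lemma~\ref{gluskin} in the Appendix, with probability $1-o(1)$ every $S:X\to Y$ satisfies
\begin{equation}\label{bulkS}
\ell(S_0)\lesssim\lambda^7\|S\|,\qquad\mbox{where } S_0x=S(x,0,0).
\end{equation}
Likewise, the vectors $(\sqrt{n-d}\,He_j,\sqrt d\,Z_0e_j)$ are independent of $X$, and $\Phi_0e_j\in B_Y$. Apply the same lemma to $(y,z)\mapsto T(y/\sqrt{n-d},z/\sqrt d)$. With probability $1-o(1)$, every $T:Y\to X$ satisfies
\begin{equation}\label{bulkT}
\ell(T|_{\R^{n-d}})\lesssim\lambda^7\|T\|,\qquad \ell(T|_{\R^d})\lesssim\lambda^5\|T\|.
\end{equation}
From now on we fix matrices with all these properties.

\section{A trace estimate}

The goal of this section is the following inequality.

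\begin{theorem}\label{trace}
If $S:X\to Y$ and $T:Y\to X$ have norm at most $1$, then
$$
|\tr(SWT)|\lesssim\lambda^5 .
$$
\end{theorem}

Fix such $S$ and $T$. Let $i_1,\dots,i_s$ be indices, not necessarily distinct, with $s\leq\lambda^8$. Put $\eta=\sum_{r\leq s}\gamma_re_{i_r}$, where the $\gamma_r$ are independent standard Gaussian variables. Each coordinate of $G'\eta$ has standard deviation $\lesssim\lambda^{-7}\sqrt s$, so
$$
(\E\|\eta\|_V^2)^{1/2}\lesssim s+\lambda^{11}\lambda^{-7}\sqrt s\lesssim\lambda^4\sqrt s .
$$
Hence there is $1\leq\omega\lesssim1$ such that the operator $A\xi=\omega^{-1}\lambda^{-4}S\Psi(0,\xi)$ satisfies
\begin{equation}\label{type}
\Big(\E\Big\|\sum_{r\leq s}\gamma_rAe_{i_r}\Big\|_Y^2\Big)^{1/2}\leq\sqrt s
\end{equation}
for all such sequences. In particular $Ae_i\in B_Y$, and we fix decompositions
$$
Ae_i=\sum_\theta\Phi_\theta a_i^\theta,\qquad a_i^\theta\in U_\theta .
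$$
Next apply Lemma~\ref{lift} to $S_0$ and to the quotient map taking $\prod_\theta U_\theta$ onto $B_Y$. By (\ref{bulkS}) we get
\begin{equation}\label{F}
S_0=\sum_\theta\Phi_\theta F_\theta,\qquad\mbox{where } f^\theta=\rho(F_\theta)\mbox{ satisfies }\|f^\theta\|_{U_\theta}\lesssim\lambda^7 .
\end{equation}
Here we used that $\|\rho(F)\|_p\leq\sqrt{\pi/2}\,\E\|Fg\|_p$ for $p=1$ and $p=\infty$.

The first step is to show that, for each $\theta$, all the vectors $a^\theta_i$ are concentrated on one small set of coordinates.

\begin{lemma}\label{support}
For each $\theta$ there are increasing sets $J_\theta(k)$, $1\leq k\leq k_\theta$, such that $|J_\theta(k)|\leq2k$, the set $J_\theta(k)$ contains the $k$ largest coordinates of $f^\theta$, and
$$
|a_i^\theta-P_{J_\theta(k)}a_i^\theta|\lesssim\bar\theta/\sqrt k\qquad\mbox{for all }i\leq N.
$$
\end{lemma}

\noindent{\bf Proof.} Take any sequence $i_1,\dots,i_s$ with $s\leq\lambda^8$, and let $D_\theta$ be the matrix with columns $a^\theta_{i_1},\dots,a^\theta_{i_s}$. By (\ref{type}) and Lemma~\ref{lift},
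$$
\sum_\theta\Phi_\theta D_\theta=\sum_\theta\Phi_\theta Q_\theta\qquad\mbox{with}\qquad[Q_\theta]\lesssim\bar\theta\lambda^4=\sqrt{k_\theta}.
$$
Let $Q'_\theta$ retain the $k_\theta$ longest rows of $Q_\theta$, and let $D'_\theta$ retain the $k_\theta$ entries of largest modulus in each column of $D_\theta$. By (\ref{shell}) and (\ref{upper}), the matrices $Q_\theta-Q'_\theta$ and $\Phi_\theta(Q_\theta-Q'_\theta)$ have Hilbert--Schmidt norm $\lesssim1$. By the same inequalities, every column of $D_\theta-D'_\theta$ and of $\Phi_\theta(D_\theta-D'_\theta)$ has length $\lesssim\lambda^{-4}$. Since $s\leq\lambda^8$,
$$
\Big\|\sum_\theta\Phi_\theta(D'_\theta-Q'_\theta)\Big\|_{\HS}\lesssim1 .
$$
The columns of $D'_\theta-Q'_\theta$ are $2\lambda^{10}$-sparse, so (\ref{iso}) yields
$$
\|D_\theta-Q'_\theta\|_{\HS}\lesssim1\qquad\mbox{for every }\theta .
$$

Now fix $\theta$, let $\delta=k_\theta^{-1/2}$, and associate with the sequence the quantities
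$$
p_j=\big(\rho(D_\theta)_j^2+\delta^2\big)^{1/2},\qquad \Sigma=\sum_j(p_j-\delta).
$$
Since $\sqrt{(\alpha+\beta)^2+\delta^2}-\delta\leq\alpha+\beta^2/(2\delta)$ for $\alpha,\beta\geq0$, we have
$$
\Sigma\leq[Q'_\theta]+\frac1{2\delta}\|D_\theta-Q'_\theta\|^2_{\HS}\lesssim\sqrt{k_\theta}.
$$
Start with the empty sequence, for which $\Sigma=0$, and append $\lambda^8$ indices, each time choosing one that increases $\Sigma$ the most. At some step the increase is $\lesssim\lambda^{-8}\sqrt{k_\theta}$. Let $(p_j)$ correspond to the sequence just before that step. Then for every $i$ the vector $a=a_i^\theta$ satisfies
\begin{equation}\label{greedy}
\sum_j\frac{a_j^2}{2p_j+|a_j|}\leq\sum_j\Big(\sqrt{p_j^2+a_j^2}-p_j\Big)\lesssim\lambda^{-8}\sqrt{k_\theta}.
\end{equation}

Let $J_\theta(k)$ consist of the $k$ largest coordinates of $(p_j)$ and the $k$ largest coordinates of $f^\theta$, with ties broken in a fixed way. Outside this set, $p_j\leq\delta+\Sigma/k\lesssim\sqrt{k_\theta}/k$. Hence by (\ref{greedy}),
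$$
\sum_{j\notin J_\theta(k),\ |a_j|\leq p_j}a_j^2\lesssim\frac{k_\theta}{\lambda^8k}=\frac{\bar\theta^{\,2}}k .
$$
If $\theta\geq1$, no $j$ has $|a_j|>p_j$, because $|a_j|\leq(\theta\lambda^6)^{-1}\leq\delta$. If $\theta=0$, then (\ref{greedy}) shows that such coordinates have total $\ell_1$-norm $\lesssim\lambda^{-4}\leq k^{-1/2}$. \qed

\medskip
Write $J_\theta=J_\theta(k_\theta)$. We split $J_0$ into the sets
$$
I_1=J_0(1),\qquad I_k=J_0(k)\setminus J_0(k/2),\quad k=2,4,\dots,\lambda^8 .
$$
The second step is to find one linear lifting of $T$ that obeys several estimates at once.

\begin{lemma}\label{simult}
There is a linear map $M:\R^n\to\R^{2N}$ with $\Psi M=T$ such that
\begin{itemize}
\item[(i)] $[M]\lesssim\lambda^7$;
\item[(ii)] $[M\Phi_0P_{I_k}]\lesssim\lambda^3\sqrt k$ for $k=1,2,4,\dots,\lambda^8$;
\item[(iii)] for $\theta\geq1$, $M\Phi_\theta P_{J_\theta}=KP_{J_\theta}+L_\theta$, where the columns of $K$ have $\ell_1$-norm at most $2$ and $[L_\theta]\lesssim\lambda^5$.
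\end{itemize}
\end{lemma}

\noindent{\bf Proof.} By Lemma~\ref{lift} and (\ref{rows}), every $u:\R^p\to X$ has a lifting $\tilde u$ through $\Psi$ with $[\tilde u]\lesssim\ell(u)$. Lifting the two operators in (\ref{bulkT}) separately, we obtain $M^0$ with
$$
\Psi M^0=T,\qquad[M^0]\lesssim\lambda^7,\qquad[M^0|_{\R^d}]\lesssim\lambda^5 .
$$
We next choose a preimage $v_{\theta j}\in\R^{2N}$ of $T\Phi_\theta e_j$ for each $\theta$ and each $j\in J_\theta$. If $|J|\leq2\lambda^{10}$, the operator $(\Phi_\theta-\Phi_0)P_J$ has range in $\R^d$ and, by (\ref{iso}), norm $\lesssim1$.

Since $T\Phi_0e_j\in B_X$, there is a matrix $K$ with $\Psi K=T\Phi_0$ whose columns have $\ell_1$-norm at most $2$. For $\theta\geq1$ put
$$
L_\theta=M^0(\Phi_\theta-\Phi_0)P_{J_\theta},\qquad v_{\theta j}=Ke_j+L_\theta e_j .
$$
Then $\Psi v_{\theta j}=T\Phi_\theta e_j$ and $[L_\theta]\lesssim\lambda^5$.

For $\theta=0$ we claim that $\ell(T\Phi_0P_{I_k})\lesssim\lambda^3\sqrt k$. If $k\leq\lambda^6$, this follows from the triangle inequality. Otherwise choose $\sigma\in\Theta\setminus\{0\}$ with $\sigma^2\lambda^6\leq k\leq2\sigma^2\lambda^6$. Then
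$$
\ell(T\Phi_\sigma P_{I_k})\leq(\E\|P_{I_k}g\|_{U_\sigma}^2)^{1/2}\lesssim k/\sigma+\sigma\lambda^6\lesssim\lambda^3\sqrt k,
$$
while $\ell(T(\Phi_\sigma-\Phi_0)P_{I_k})\lesssim\lambda^5$ by (\ref{bulkT}). This proves the claim. So we can choose preimages $v_{0j}$, $j\in I_k$, which form the columns of a matrix $R_k$ with $[R_k]\lesssim\lambda^3\sqrt k$.

These preimages are close to those given by $M^0$. Indeed, (\ref{tail}) gives
$$
\sum_{j\in I_k}\tau_{2\kappa}(v_{0j})^2\lesssim\frac{\lambda^6k}{\kappa}\lesssim1,\qquad
\sum_{j\in J_\theta}\tau_{2\kappa}(v_{\theta j})^2\lesssim\frac{|J_\theta|+\lambda^{10}}\kappa\lesssim1\quad(\theta\geq1),
$$
and, for every $\theta$,
$$
\sum_{j\in J_\theta}\tau_\kappa(M^0\Phi_\theta e_j)^2\leq[M^0\Phi_\theta P_{J_\theta}]^2/\kappa\lesssim1 .
$$
If $w=(\xi,\eta)\in\ker\Psi$, then $G'\xi=G'\eta=0$, so $|w|\lesssim\tau_{3\kappa}(w)$ by (\ref{l1}). Applying this to $w_{\theta j}=v_{\theta j}-M^0\Phi_\theta e_j$, we get
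$$
\sum_\theta\sum_{j\in J_\theta}|w_{\theta j}|^2\lesssim1 .
$$

By (\ref{iso}), the vectors $\Phi_\theta e_j$, $\theta\in\Theta$, $j\in J_\theta$, are the columns of an injective matrix with singular values at least $1/2$. Define $R$ by $R\Phi_\theta e_j=w_{\theta j}$, and by $R=0$ on the orthogonal complement of these vectors. Then $\Psi R=0$ and $\|R\|_{\HS}\lesssim1$, whence $[R]\leq\sqrt{2N}\|R\|_{\HS}\lesssim\lambda^7$. The map $M=M^0+R$ satisfies (i). It satisfies (ii) and (iii) because $M\Phi_\theta e_j=v_{\theta j}$. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{trace}.} Let $M_1$ and $M_2$ consist of the first and the last $N$ rows of $M$. By (\ref{Wpsi}),
$$
\tr(SWT)=\lambda^2\big(\omega\tr(AM_1)+\tr(S_0GM_2)\big).
$$
We show that both traces on the right have modulus $\lesssim\lambda^3$.

Let $A_\theta$ be the matrix with columns $a_1^\theta,\dots,a_N^\theta$. By Lemma~\ref{support} and (\ref{upper}), the columns of $A-\sum_\theta\Phi_\theta P_{J_\theta}A_\theta$ have length $\lesssim\lambda^{-4}$. By (\ref{rows}) and (i), this difference contributes $\lesssim\lambda^3$ to the first trace. It remains to estimate
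$$
\tr\big((P_{J_\theta}A_\theta)(M_1\Phi_\theta P_{J_\theta})\big)
$$
for each $\theta$. For $\theta=0$ we split $J_0$ into the sets $I_k$. The columns of $P_{I_k}A_0$ have length $\lesssim k^{-1/2}$, so by (\ref{rows}) and (ii) each $I_k$ contributes $\lesssim\lambda^3$. For $\theta\geq1$ we use (iii). The entries of $A_\theta$ are bounded by $(\theta\lambda^6)^{-1}$, and its columns have length at most $\lambda^{-3}$. So the contribution is at most
$$
\frac{2|J_\theta|}{\theta\lambda^6}+\lambda^{-3}[L_\theta]\lesssim\theta\lambda^2+\lambda^2\lesssim\lambda^3 .
$$
Thus $|\tr(AM_1)|\lesssim\lambda^3$.

For the second trace, put $t_{\theta j}=\tau_{2\kappa}(M\Phi_\theta e_j)$. By (\ref{F}), the bound $\|G\|\lesssim1$ and (\ref{l1}),
\begin{align}
|\tr(S_0GM_2)|&\lesssim\sum_{\theta,j}f^\theta_j\,|M_2\Phi_\theta e_j|\notag\\
&\lesssim\lambda^{-7}\sum_{\theta,j}f^\theta_j\,\|G'M_2\Phi_\theta e_j\|_1+\sum_{\theta,j}f_j^\theta\, t_{\theta j}.\label{second}
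\end{align}
The operator $\lambda^2G'M_2$ is the third component of $T$. By the definition of $V$, each of the $m$ rows $\psi$ of $G'M_2$ therefore satisfies $\|\psi\|_{Y^*}\leq\lambda^{-11}$. Since $U_\theta$ is invariant under changes of signs, (\ref{F}) gives
$$
\sum_jf_j^\theta\,|\psi(\Phi_\theta e_j)|\leq\|f^\theta\|_{U_\theta}\|\psi\|_{Y^*}\lesssim\lambda^{-4}.
$$
So the first term in (\ref{second}) is $\lesssim\lambda^{-7}m\lambda^{-4}\lesssim\lambda^3$.

We divide the last sum in (\ref{second}) into three parts, and in each use the Cauchy--Schwarz inequality and (\ref{tail}). For $\theta=0$ and $j\in I_k$, we have $|P_{I_k}f^0|\lesssim\lambda^7/\sqrt k$ by (\ref{shell}), so (ii) gives
$$
\sum_{j\in I_k}f^0_j\,t_{0j}\lesssim\frac{\lambda^7}{\sqrt k}\cdot\frac{\lambda^3\sqrt k}{\sqrt\kappa}\lesssim\lambda^3 .
$$
For $\theta\geq1$ and $j\in J_\theta$, (iii) gives $t_{\theta j}\leq2/\sqrt\kappa+\tau_\kappa(L_\theta e_j)$. As $\|f^\theta\|_1\lesssim\lambda^8$ and $|f^\theta|\lesssim\lambda^4$,
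$$
\sum_{j\in J_\theta}f_j^\theta\, t_{\theta j}\leq\frac{2\|f^\theta\|_1+|f^\theta|\,[L_\theta]}{\sqrt\kappa}\lesssim\lambda^2 .
$$
Finally, for any $\theta$, the complement of $J_\theta$ is covered by the blocks $\Delta_b$, $b\geq1$, of size $k_\theta$ associated with $f^\theta$ in (\ref{shell}). By (i) and (\ref{iso}), $[M\Phi_\theta P_{\Delta_b}]\lesssim\lambda^7$. Hence
$$
\sum_{j\notin J_\theta}f_j^\theta\, t_{\theta j}\leq\sum_{b\geq1}|P_{\Delta_b}f^\theta|\,\frac{[M\Phi_\theta P_{\Delta_b}]}{\sqrt\kappa}\lesssim\frac{\|f^\theta\|_1}{\sqrt{k_\theta}}\lesssim\lambda^3 .
$$
Summing over the $O(\log n)$ values of $k$ and $\theta$, we obtain $|\tr(S_0GM_2)|\lesssim\lambda^3$. \qed

\section{Large weak distances}

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for every sufficiently large $n$ some $n$-dimensional normed spaces $X$ and $Y$ satisfy
$$
d_w(X,Y)\geq\wf(X,Y)\geq\frac{c\,n^{9/14}}{(\log n)^C}.
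$$
\end{theorem}

\noindent{\bf Proof.} Take the spaces of Section~\ref{spaces}. Replace $X$ by $X\oplus_1\ell_1^{n-3m}$ and extend $W$ by zero. Theorem~\ref{trace} remains valid, because the original space is the range of a projection of norm one. If $I_X=\sum_kT_kS_k$, then
$$
m=\tr W=\sum_k\tr(S_kWT_k)\lesssim n^{5/14}\sum_k\|S_k\|\,\|T_k\| .
$$
Since $m=\lfloor n/3\rfloor$, the result follows. \qed

\medskip
\noindent{\bf Remark.} We do not know whether the exponent $9/14$ is optimal. Also, since $W$ is not the identity, Theorem~\ref{trace} does not bound the ratio of tensor norms studied in \cite{ALPSW}.

\section{Appendix}

Here we prove the two probabilistic facts used in Section~\ref{spaces}. The first is standard.

\begin{lemma}\label{rip}
With probability $1-o(1)$, the norms of $G$, $G'$ and $H$ are $\lesssim1$, the entries of $G'$ have modulus $\lesssim\lambda^{-7}$, and (\ref{l1}) and (\ref{iso}) hold.
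\end{lemma}

\noindent{\bf Proof.} The first two assertions are the usual bounds for Gaussian matrices. Let $\Gamma$ be a $p\times q$ standard Gaussian matrix, let $\|\cdot\|\leq|\cdot|$ be a norm on $\R^p$, and let $\mathcal T\subset S^{q-1}$ be compact. Put $w=\E\max_{t\in\mathcal T}\langle h,t\rangle$, where $h$ is standard Gaussian in $\R^q$. Gordon's inequalities \cite{Go} state that
$$
\E\|g\|-w\leq\E\min_{t\in\mathcal T}\|\Gamma t\|\leq\E\max_{t\in\mathcal T}\|\Gamma t\|\leq\E\|g\|+w .
$$
Both extrema are $1$-Lipschitz functions of $\Gamma$, and for the set of $s$-sparse unit vectors $w\leq C\sqrt{s\log q}$. So if $s\log q=o(p)$, Gaussian concentration shows that, with probability $1-o(1)$, $\|\Gamma t\|=\E\|g\|+o(\sqrt p)$ uniformly on this set.

Apply this to $\sqrt d\,(Z_\theta)_{\theta\in\Theta}$, with the Euclidean norm and $s=2\lambda^{10}|\Theta|$. Together with $\|H\|\lesssim1$, this gives (\ref{iso}). Next apply it to $\sqrt m\,G'$, with the norm $m^{-1/2}\|\cdot\|_1$ and $s=3\kappa$. If $u'$ is a best $3\kappa$-sparse approximation of $u$, we get
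$$
|u'|\leq Cm^{-1/2}\|G'u'\|_1\leq Cm^{-1/2}\|G'u\|_1+C\|G'\|\,|u-u'| ,
$$
which implies (\ref{l1}). \qed

\medskip
The second lemma combines a net argument of Gluskin's type with Theorem~\ref{pisier}.

\begin{lemma}\label{gluskin}
Let $E$ be a fixed normed space of dimension at most $n$, let $p\leq n$, and let $g_1,\dots,g_N$ be independent standard Gaussian vectors in $\R^p$. With probability $1-o(1)$, uniformly in $E$ and $p$, every $u:\R^p\to E$ satisfies
$$
\ell(u)\leq C\log^2n\,\max_{i\leq N}\|ug_i\| .
$$
\end{lemma}

\noindent{\bf Proof.} For $k\leq p$, call a pair $(v,P)$ admissible if $v:E\to\R^k$ satisfies $\ell(v^*)\leq1$ and $P:\R^p\to\R^k$ has orthonormal rows. The body
$$
\mathcal K_v=\eps k\,v(B_E)+\eps\sqrt k\,B_2^k
$$
has Gaussian mean width at most $2\eps k$. By Urysohn's inequality its volume is at most $(C\eps)^k\leq e^{-k}$, for a small absolute constant $\eps$. For a fixed admissible pair, the probability that $Pg_i\in\mathcal K_v$ for all $i$ is therefore at most $e^{-kN}$.

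Take $n^{-2}$-nets of the admissible $v$, in the norm $\ell(v^*)\geq\|v\|$, and of the admissible $P$, in the operator norm. They give at most $(3n^2)^{2kn}$ pairs. Since $N\geq n\log^2n$, with probability $1-o(1)$ the above event fails for all these pairs and all $k$, and moreover $|g_i|\leq n$ for all $i$. On this event no admissible pair satisfies
\begin{equation}\label{forbidden}
Pg_i\in\eps k\,v(B_E)\qquad\mbox{for all }i\leq N .
\end{equation}
Indeed, passing to the nearest pair in the nets causes an error of at most $2/n\leq\eps\sqrt k$.

Suppose now that $ug_i\in B_E$ for all $i$. Apply Theorem~\ref{pisier} to an $E^*$-valued function that norms $x\mapsto ux$ in Gaussian $L_2$. This gives $v:E\to\R^p$ with
$$
\ell(v^*)\leq1,\qquad \ell(u)\leq C\log n\,\tr(vu).
$$
Let $s_1\geq s_2\geq\dots$ be the singular values of $vu$. If $s_k>0$, there is a contraction $Q:\R^p\to\R^k$ with $Qvu=s_kP$, where $P$ has orthonormal rows. The pair $(Qv,P)$ is admissible, and $Pg_i\in s_k^{-1}Qv(B_E)$ for all $i$. As (\ref{forbidden}) is excluded, $s_k\leq1/(\eps k)$. Hence $\tr(vu)\leq\sum_ks_k\leq C\log n$. \qed

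\end{document}
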